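# Deterministic Covering and Packing in Nearly Logarithmic Time via Sampling by Groups

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the deterministic complexity of distributed approximation. In the LOCAL model, Dominating Set has long been known to admit a randomized $O(\log\Delta)$-approximation in $O(\log n)$ rounds, whereas derandomization through network decomposition takes $\widetilde O(\log^2 n)$ rounds. Is the additional logarithmic factor necessary? We show that it is not. For every constant $\varepsilon>0$, we give a deterministic $(1+\varepsilon)(1+\ln(\Delta+1))$-approximation for weighted Dominating Set in $\log n\cdot(\log\log n)^{O(1)}$ rounds, and the corresponding result for weighted Set Cover. In the same number of rounds, we find an independent set of size $\Omega(n/(\Delta+1))$ and an $O(r)$-approximate matching in a hypergraph of arbitrary rank $r$. Here $n$ is the number of vertices and $\Delta$ is the maximum degree.

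The key ingredient is a frequency reduction for Set Cover. It lowers the number of sets containing each element from $f$ to $\lceil\sqrt f\rceil$ while almost preserving the fractional optimum. Random sampling would achieve this, but each element depends on too many random choices for a direct derandomization. We let the members of a ruling set sample on behalf of groups of sets, using the universal tables of Brandt, Latypov, and Schneider. Many elements may remain undercovered, but we prove that they have a cheap fractional cover. Eight repetitions make this cover cheap enough to round by a threshold.

## 1 Introduction

A standard way to design a distributed approximation algorithm is to solve a linear program and round its solution. In the LOCAL model, the first step needs no randomness, since each vertex can output the expectation of its variable [15]. The second step is different. Independent rounding takes a constant number of rounds, while deterministic rounding must coordinate the choices of many vertices.

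Dominating Set is the basic example. It asks for a cheapest vertex set that meets every closed neighborhood. Kuhn, Moscibroda, and Wattenhofer (KMW) [17] compute a nearly optimal fractional solution in $O(\log n)$ rounds and round it to an $O(\log\Delta)$-approximation in expectation. The fastest known network decomposition [8], combined with conditional expectations [10], derandomizes this algorithm in $\widetilde O(\log^2 n)$ rounds. Local rounding gives $O(\log^3\Delta+\log^*n)$ rounds [5]. Throughout, $\widetilde O$ hides factors polynomial in $\log\log n$.

Recently, Brandt, Latypov, and Schneider [2] obtained a deterministic $\widetilde O(\log n)$-round algorithm for maximal matching. Their derandomization applies because every vertex that makes a choice samples $\Theta(\log n)$ objects of its own. In Dominating Set, all $n$ vertices make a choice, but the entire sample may contain only about $(n/\Delta)\log\Delta$ of them. This leaves the following question:

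> *Can the logarithmic approximation for Dominating Set and Set Cover be computed deterministically in nearly logarithmic time?*

### 1.1 Our Results

We give a positive answer, even with arbitrary costs and with leading coefficient arbitrarily close to one. The same method also applies to packing problems.

#### 1.1.1 Covering

**Theorem 1.1** (Covering; informal version of Theorem 5.1 and Corollary 5.4). For every constant $\varepsilon>0$, weighted Set Cover with sets of size at most $s$ has a deterministic $(1+\varepsilon)(1+\ln s)$-approximation in $\widetilde O(\log n)$ LOCAL rounds. The same holds for weighted Dominating Set with $s=\Delta+1$.

The guarantee holds against the fractional optimum, and the round complexity is independent of the range of the costs. To our knowledge, the best previously stated deterministic bound in terms of $n$ was $\widetilde O(\log^2n)$. Table 1 compares the bounds.

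**Table 1.** Selected logarithmic approximations for Dominating Set, for constant $\varepsilon$. Randomized ratios are in expectation.

| Type | Approximation ratio | Rounds | Reference |
|---|---|---|---|
| Randomized | $O(\log\Delta)$ | $O(\log n\log\Delta)$ | [13] |
| Randomized | $O(\log\Delta)$ | $O(\log n)$ | [17] |
| Deterministic | $(1+\varepsilon)(1+\ln(\Delta+1))$ | $2^{O(\sqrt{\log n\log\log n})}$ | [4] |
| Deterministic | $O(\log\Delta)$ | $O(\log^3\Delta+\log^*n)$ | [5] |
| Deterministic | $O(\log\Delta)$ | $\widetilde O(\log^2n)$ | From [8, 10, 17] |
| Deterministic | $(1+\varepsilon)(1+\ln(\Delta+1))$ | $\widetilde O(\log n)$ | Corollary 5.4 |

Our bound matches the randomized KMW bound up to a factor polynomial in $\log\log n$. We do not prove a matching lower bound. Our algorithms use unrestricted messages and local computation, whereas those of [4, 5, 13] work with short messages.

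#### 1.1.2 Packing

**Theorem 1.2** (Packing; informal version of Corollary 6.3). In $\widetilde O(\log n)$ deterministic LOCAL rounds, one can find an independent set of size $\Omega(n/(\Delta+1))$ in any graph, and an $O(r)$-approximate maximum matching in any hypergraph of rank $r$.

For comparison, a maximal independent set gives both guarantees in $\widetilde O(\log^{5/3}n)$ rounds [8]. The case $r=2$ follows from [2].

### 1.2 Technical Overview

Let $x$ be a fractional cover of total value $|x|$, and assume unit costs. We would like to sample each set $S$ about $Kx_S$ times, so that every element is covered about $K$ times.

**1. Reducing the number of vertices that choose.** The tables of [2] supply each vertex with polynomially many fixed random tapes. They let $a$ vertices avoid a bad event without agreeing on their choices, provided that its probability is at most $n^{-Ca}$ for a large constant $C$. A sample of size $K|x|$ offers failure probability only about $\exp(-K|x|)$, so we cannot let every set choose for itself. We therefore compute a ruling set of elements, no two of which lie in a common set. By LP duality there are at most $|x|$ of them. Each samples on behalf of the sets nearest to it.

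**2. Measuring failure by the cost of repair.** A single element may depend on many groups, and we cannot guarantee that it is covered. We bound instead the fractional cover number of the undercovered elements. If this number is large, duality gives a long sequence of undercovered elements that meets every set only $O(\log n)$ times. Such a sequence is unlikely enough to exist that the tables apply. The undercovered elements then have a fractional cover of value $|x|\log^{O(1)}n/K$ (Lemma 4.1).

**3. Rounding the repair.** Repairing the sample is another instance of the rounding problem. With polylogarithmic $K$, repeating until nothing remains would take nearly logarithmically many passes. Suppose, however, that each element lies in at most $f$ sets. Threshold rounding then loses only a factor $f$. For $K=\lceil\sqrt f\rceil$, eight passes lower the cost of repair by a factor $f^2$, which makes this loss affordable. The resulting solution has entries that are multiples of $1/K$, so each element needs only $K$ of its sets (Proposition 5.2).

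After $O(\log\log n)$ such reductions, the frequency is polylogarithmic and local rounding finishes the computation.

### 1.3 Related Work

**Distributed covering.** KMW [17] prove that polylogarithmic approximation for Dominating Set requires $\Omega(\sqrt{\log n/\log\log n})$ rounds. With unrestricted computation, covering and packing integer programs admit deterministic $(1+\varepsilon)$-approximations in polylogarithmically many rounds [12, 20]. These algorithms use network decomposition, which we never compute.

**Local rounding.** Ghaffari and Kuhn [11] and Faour, Ghaffari, Grunau, Kuhn, and Rozhoň [5] developed deterministic rounding for pairwise objectives. Our final rounding step follows their method. Ghaffari and Grunau [7] accelerated it by first sampling inside the clusters of a partition in which each vertex sees few clusters. For approximate matching, this gives $\widetilde O(\log^{4/3}n)$ rounds [7], later improved to $\widetilde O(\log^{6/5}n)$ [9]. Our groups also sample internally, but an element may see arbitrarily many of them.

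**Derandomization by universal tables.** The closest work is that of Brandt, Latypov, and Schneider [2]. Lemma 3.2 is their table construction, stated for general events. The strategy of enforcing a guarantee on all subsets of logarithmic-radius balls and then extending it to the whole graph is also theirs. Our contribution is the grouping that makes the tables applicable to LP rounding, the bounds on the failure events, and the frequency reduction.

**Sampling in linear programs.** We sparsify dual solutions by sampling, as Lipton and Young [18] do for mixed strategies. Sampling and then treating the violated constraints goes back to Clarkson [3]. Repeatedly reducing a degree to its square root is familiar from ruling-set algorithms [6, 8].

### 1.4 Organization of the Paper

Section 2 collects definitions and known tools. Section 3 derandomizes sampling by groups, and Section 4 applies it to fractional covers. Section 5 proves the frequency reduction and the covering results. Section 6 treats packing.

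## 2 Preliminaries

We write $[N]=\{1,\ldots,N\}$, and $\log$ has base two. In the LOCAL model, vertices exchange messages of unrestricted size with their neighbors in synchronous rounds. They have distinct identifiers in $[N]$, where $N$ is a known polynomial upper bound on $n$. We assume $N\ge2^{16}$ and put $b=\lceil\log N\rceil+1$. The accuracy parameter $\delta\in[1/N,1/100]$ is a power of two.

### 2.1 Set Systems

A set system has elements $E$ and sets $\mathcal S$ with costs $c_S>0$. Its incidence graph is the communication network. Every element belongs to some set, and empty sets are discarded. The *frequency* is the largest number of sets containing one element.

For $x\in\mathbb R_{\ge0}^{\mathcal S}$, write $|x|=\sum_Sx_S$ and $x(e)=\sum_{S\ni e}x_S$. For a family $\mathcal A$ of sets, write $x(\mathcal A)=\sum_{S\in\mathcal A}x_S$.

The vector $x$ is a *fractional cover* of $F\subseteq E$ if $x(e)\ge1$ for all $e\in F$. Let $\operatorname{lp}(F)$ and $\tau(F)$ be the minima of $c\cdot x$ and $|x|$, respectively, over these covers. The vector is a *fractional packing* if $x(e)\le1$ for all $e\in E$. Let $\nu(\mathcal A)$ be the maximum of $|x|$ over fractional packings supported on $\mathcal A$, and put $\nu=\nu(\mathcal S)$.

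### 2.2 Known Tools

We use two distributed algorithms as black boxes.

**Proposition 2.1** (Ruling sets [8, Theorem 1.2]). In $\widetilde O(\log N)$ deterministic rounds, one can compute an independent set that has a member within distance $O(\log\log N)$ of every vertex.

**Proposition 2.2** (Weighted defective coloring [14, 16]; see also [11]). Given nonnegative edge weights and $\xi\in(0,1)$, one can compute in $O(\log^*N)$ deterministic rounds a vertex coloring with $O(\xi^{-2})$ colors whose monochromatic edges carry at most a $\xi$ fraction of the total weight.

We also use the Chernoff bound. If $Z$ is a sum of independent variables with values in $[0,B]$ and $\mathbf E Z\ge\mu$, then for $\xi\in(0,1)$,
$$\Pr[Z<(1-\xi)\mu]\le\exp\bigl(-\xi^2\mu/(2B)\bigr).\tag{1}$$

The next two lemmas are known, and we include short proofs of the forms that we need. The first is the KMW algorithm made deterministic [15, 17]. Its proof uses exponential weights in place of the random shifts of [19].

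**Lemma 2.3** (Fractional solutions). Let $\beta\in(0,1/2)$ and $F\subseteq E$. In $O(\beta^{-1}\log N)$ deterministic rounds, one can compute a fractional cover of $F$ of cost at most $(1+\beta)\operatorname{lp}(F)$, and a fractional packing of value at least $(1-\beta)\nu$.

*Proof.* For covering, first restrict the system to $F$. Let $d$ be the distance in the graph joining elements that share a set. Put $\rho=\beta/2$ and $R=\lceil\log_{1+\rho}(N+1)\rceil$. For elements $z,e$, define
$$\psi_z(e)=\max\{0,(1+\rho)^{R-d(z,e)}-1\},\qquad W(e)=\sum_z\psi_z(e),\qquad \varphi_z(e)=\frac{\psi_z(e)}{W(e)}.$$
Then $W(e)\ge N$, and $\psi_z(e')\le(1+\rho)\psi_z(e)+\rho$ whenever $e,e'$ share a set. Compare the elements of a set $S$ first with the one minimizing $W$, and then with the one maximizing $W$. This gives
$$\sum_z\max_{e\in S}\varphi_z(e)\le1+2\rho,\qquad \sum_z\min_{e\in S}\varphi_z(e)\ge\frac{1-\rho}{1+\rho}\ge1-2\rho.\tag{2}$$

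Each $z$ computes a cheapest $x^z\ge0$ with $x^z(e)\ge\varphi_z(e)$ for all $e$. This takes $O(R)$ rounds, and $\sum_zx^z$ is a fractional cover. If $x^*$ is an optimal cover, the vector with entries $x^*_S\max_{e\in S}\varphi_z(e)$ is feasible for $z$. Summing its cost over $z$ and using (2) proves the bound.

For packing, $z$ maximizes $|x^z|$ subject to $x^z(e)\le\varphi_z(e)$. We compare with $x^*_S\min_{e\in S}\varphi_z(e)$ for an optimal packing $x^*$. ∎

**Lemma 2.4** (Local rounding [5, 11]). Associate a variable with each vertex of a graph. Let $L$ be an affine function, and let $Q(p)=\sum_{uv}q_{uv}p_up_v$ be a sum over edges with $q_{uv}\ge0$. Each vertex knows the coefficients involving its variable. Given a vector $p$ whose entries are multiples of $2^{-k}$ in $[0,1]$, one can compute in $O(k^3+k\log^*N)$ deterministic rounds a $0/1$ vector $X$ with
$$L(X)+Q(X)\le L(p)+2Q(p).$$

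*Proof.* Put $\Psi_j=L+(1+j/k)Q$. For $j=k,\ldots,1$, we change every odd multiple of $2^{-j}$ by $\pm2^{-j}$, turning the current vector $p$ into $p'$. Entries stay in $[0,1]$ and at most double.

Apply Proposition 2.2 with weights $q_{uv}p_up_v$ and $\xi=1/(6k)$. After the monochromatic terms are omitted, $\Psi_{j-1}$ is affine in the variables of any one color. Process the $O(k^2)$ colors in order, choosing signs so that this function never increases. The omitted terms increase by at most $2\cdot3\xi Q(p)=Q(p)/k$. Hence $\Psi_{j-1}(p')\le\Psi_j(p)$, and the lemma follows by chaining these inequalities. ∎

## 3 Deterministic Sampling by Groups

This section describes the sampling experiment shared by our applications. We then show how to find an outcome that avoids all sufficiently unlikely local events.

An *instance* consists of a set system, a vector $x$ whose entries are multiples of $N^{-2}$ in $[0,1]$, and a partition of $\mathcal S$ into *groups*. Each group has its own *leader*, a network vertex within distance $q\ge1$ of all its sets. We name a group by its leader's identifier.

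The *group graph* $H$ joins two groups if a set of one intersects a set of the other. A collection $A$ of groups is *compact* if it lies in a ball of radius $2b$ in $H$. We write $x(A)=\sum_{g\in A}x(g)$.

Fix an integer $K\in[N]$. In the *sampling experiment*, each group $g$ makes $\lceil Kx(g)\rceil$ independent draws. Each draw returns $S\in g$ with probability $x_S/x(g)$. Let $m_S$ count the draws that return $S$. Then
$$\mathbf E\,m_S\ge Kx_S,\qquad |m|\le K|x|+|V(H)|,\tag{3}$$
where the second inequality holds for every outcome.

A *local rule*, defined on some class of instances, assigns to each nonempty collection $A$ of groups an event $B_A$ concerning their draws. The event may depend only on the groups in $A$, their sets and $x$-values, and the incidences of the elements of these sets.

**Proposition 3.1** (Sampling by groups). Fix a local rule with $\Pr[B_A]\le N^{-7|A|}$ for every instance in its class and every $A$. On these instances, $O(q\log N)$ deterministic rounds suffice to compute an outcome of the sampling experiment in which no $B_A$ with compact $A$ occurs.

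Let $\Omega$ be a finite set of tapes with the uniform distribution. A *specification* is a family of events $B_A\subseteq\Omega^A$, indexed by distinct nonempty subsets $A\subseteq[N]$, with $\Pr[B_A]\le N^{-7|A|}$.

**Lemma 3.2** (Universal tables, after [2]). For any collection of at most $2^{N^3}$ specifications, there are tapes $\omega_{v,i}$, for $v\in[N]$ and $i\in[N^5]$, with the following property. Each specification admits sets $Z_v\subseteq[N^5]$ of size at most $N^3$ such that, for each of its events $B_A$,
$$i_v\notin Z_v\text{ for all }v\in A\quad\Longrightarrow\quad(\omega_{v,i_v})_{v\in A}\notin B_A.$$

*Proof.* Choose all tapes independently, and fix a specification. A *selection* is a set of pairs $\{(v,i_v):v\in A\}$ for one of its index sets $A$. It is *bad* if its tapes lie in $B_A$. The expected number of bad selections is at most
$$\sum_{a\ge1}N^aN^{5a}N^{-7a}\le\frac13.$$
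Disjoint selections use independent tapes. Thus $N^3$ pairwise disjoint bad selections exist with probability at most $3^{-N^3}$. By a union bound, some choice of tapes excludes this for every specification.

For these tapes, take a maximal family of pairwise disjoint bad selections. Let $Z_v$ contain the indices $i$ for which $(v,i)$ occurs in the family. Each selection contributes at most one index to $Z_v$, so $|Z_v|\le N^3$. By maximality, every bad selection contains a pair $(v,i)$ with $i\in Z_v$. ∎

*Proof of Proposition 3.1.* Take $\Omega=[(N^3)!]^{N^2}$. A group makes at most $N^2$ draws, and $N^2x(g)$ is an integer of size at most $N^3$. Reducing tape entries modulo this integer therefore generates the draws exactly. We may thus regard $B_A$ as a subset of $\Omega^A$.

For each instance and each group $z$, consider the specification formed by the events $B_A$ with $A$ in the radius-$2b$ ball around $z$. An instance together with $z$ can be encoded by $N^2+O(N\log N)$ bits, and in particular by $N^3$ bits. Lemma 3.2 applies to all these specifications at once. Every vertex finds the same tables by exhaustive search, without communication.

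Leaders adjacent in $H$ are at network distance at most $2q+2$. In $O(qb)$ rounds, each leader learns its specification, computes the sets $Z_v$, and sends them to the leaders in its ball. Each leader has at most $N\cdot N^3<N^5$ indices excluded, and it uses the first remaining tape. Every compact $A$ occurs in the specification of some leader, so $B_A$ is avoided. ∎

To pass from compact collections to the whole instance, we use ball growing [1]. This step appears only in the analysis.

**Lemma 3.3** (Ball growing). Give positive weights to a collection $U$ of groups, with total weight $w$ at most $4N$ times the minimum weight.

1. There are compact subsets of $U$, whose weights sum to at most $2w$, such that every clique of $H[U]$ lies in one of them.
2. There are pairwise disjoint and nonadjacent compact subsets of $U$ whose weights sum to at least $w/2$.

*Proof.* Starting from $H[U]$, repeatedly choose a remaining vertex. Take the least $r$ for which its radius-$(r+1)$ ball $A$ in the remaining graph has at most twice the weight of its radius-$r$ ball $C$. Then $r\le\log(4N)$, so both balls are compact.

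For Item 1, record $A$ and delete $C$. When the first vertex of a clique is deleted, the whole clique lies in $A$. For Item 2, record $C$ and delete $A$. In both cases, the weight bound follows because the deleted sets partition $U$. ∎

## 4 Sampling a Fractional Cover

We now sample a fractional cover so that the undercovered elements are cheap to cover fractionally. We first treat unit costs and then reduce general costs to this case.

### 4.1 Unit Costs

**Lemma 4.1** (Sampling with unit costs). Let $\eta\in(0,1]$, and let $K$ be an integer with
$$\Lambda_\eta:=\frac{56\,b\ln N}{\delta^2\eta^2}\le K\le N.$$
Suppose the entries of $x$ are multiples of $N^{-2}$ in $[0,1]$, and $x(e)\ge\eta$ for every element $e$. In $\widetilde O(\log N)$ deterministic rounds, one can compute $m\in\mathbb Z_{\ge0}^{\mathcal S}$ such that the set $F=\{e:m(e)<(1-\delta)Kx(e)\}$ satisfies
$$|m|\le(1+\delta)K|x|,\qquad \tau(F)\le\frac{\Lambda_\eta}{K}|x|.$$

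*Proof.* Apply Proposition 2.1 to the graph joining elements that share a set, and use the selected elements as leaders. Assign each set to its nearest leader, breaking ties by identifiers. This gives $q=O(\log\log N)$. No set contains two leaders, and each leader $e$ has $x(e)\ge\eta$. Hence
$$|V(H)|\le|x|/\eta.\tag{4}$$
Since $1/\eta\le\delta K$, the bound on $|m|$ follows from (3).

**The bad events.** Put
$$\kappa=\frac{\delta^2\eta K}{4b}\ge\ln N,\qquad\gamma=\frac{7\ln N}{\kappa}.$$
For a collection $A$ of groups, let $E_A$ consist of the elements all of whose sets lie in groups of $A$. Let $B_A$ be the event that $\tau(F\cap E_A)>\gamma|A|$. This is a local rule. We claim that $\Pr[B_A]\le N^{-7|A|}$ in the sampling experiment.

**Extracting a witness.** Put $\ell=\lceil\gamma|A|\rceil$. Call a sequence $e_1,\ldots,e_\ell\in E_A$ *spread* if every set contains at most $b$ of its terms, counted with repetition. We show that $B_A$ implies the existence of a spread sequence in $F$.

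Suppose $t:=\tau(F\cap E_A)>\gamma|A|$. Then $F\cap E_A$ is nonempty, so $t\ge1$ and $\ell\le2t$. By LP duality, there is a distribution on $F\cap E_A$ that gives each set probability at most $1/t$. Draw $\ell$ elements independently from it. A fixed set contains at least $b$ of them with probability at most
$$\binom{\ell}{b}t^{-b}\le\frac{2^b}{b!}\le2^{-b}\le\frac1{2N},$$
where $b!\ge4^b$ because $b\ge9$. A union bound over the sets gives the required sequence.

**Bounding the probability of a witness.** Fix a spread sequence, and put
$$Z=\sum_{j=1}^\ell m(e_j),\qquad\mu=K\sum_{j=1}^\ell x(e_j)\ge K\eta\ell.$$
Each draw contributes between $0$ and $b$ to $Z$, and $\mathbf EZ\ge\mu$ by (3). If the whole sequence lies in $F$, then $Z<(1-\delta)\mu$. By (1), this has probability at most $e^{-2\kappa\ell}$. There are at most $N^\ell$ sequences, so
$$\Pr[B_A]\le N^\ell e^{-2\kappa\ell}\le e^{-\kappa\ell}\le e^{-\kappa\gamma|A|}=N^{-7|A|}.$$

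**Combining the local bounds.** Compute $m$ by Proposition 3.1. Apply Item 1 of Lemma 3.3 to all groups with unit weights, obtaining compact collections $A_i$. The groups that have a set containing a given element form a clique of $H$. Therefore the sets $E_{A_i}$ cover $E$. Subadditivity of $\tau$ and (4) give
$$\tau(F)\le\sum_i\tau(F\cap E_{A_i})\le\gamma\sum_i|A_i|\le\frac{2\gamma}{\eta}|x|=\frac{\Lambda_\eta}{K}|x|.\qquad∎$$

### 4.2 General Costs

We sample each class of nearly equal costs separately. A preliminary step ensures that an element depends on few classes. Fix
$$J=\lceil4\log_{1+\delta}N\rceil+1,\qquad\eta=\delta/J,\qquad\Lambda=2\Lambda_\eta=O(\delta^{-6}\log^4N).$$

**Lemma 4.2** (Sampling with costs). Let $F\subseteq E$, and let $K$ be an integer with $\Lambda\le K\le N$. In $\delta^{-1}\widetilde O(\log N)$ deterministic rounds, one can compute a set $F'\subseteq F$ and a vector $y\ge0$ of multiples of $1/K$ such that:

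1. $y(e)\ge1-3\delta$ for every $e\in F\setminus F'$;
2. $c\cdot y\le(1+\delta)^4\operatorname{lp}(F)$;
3. $\operatorname{lp}(F')\le(\Lambda/K)\operatorname{lp}(F)$.

*Proof.* Compute a fractional cover of $F$ by Lemma 2.3 with $\beta=\delta$. Truncate its entries at one and round them down to multiples of $N^{-2}$. The resulting vector $x$ satisfies $c\cdot x\le(1+\delta)\operatorname{lp}(F)$ and $x(e)\ge1-\delta$ on $F$.

Let $w_e$ be the minimum cost of a set containing $e$. Call $e\in F$ *cheap* if some $S\ni e$ has $x_S>0$ and $c_S\ge N^4w_e$. Each cheap element selects a cheapest set containing it and charges the cost to such an $S$. The total charge to $S$ is at most $c_S/N^3\le\delta c_Sx_S$. Thus the indicator vector $y^{\rm ch}$ of the selected sets costs at most $\delta\,c\cdot x$.

For $j\in\mathbb Z$, let $x^j$ be the restriction of $x$ to the sets with costs in $[(1+\delta)^j,(1+\delta)^{j+1})$. Form the system consisting of these sets and the non-cheap elements $e\in F$ with $x^j(e)\ge\eta$. Apply Lemma 4.1 to all these systems in parallel, obtaining vectors $m^j$ and undercovered sets $F^j$. Put
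$$y=y^{\rm ch}+\frac1K\sum_jm^j,\qquad F'=\bigcup_jF^j.$$

Item 1 is immediate for cheap elements. For any other $e\in F$, the sets contributing to $x(e)$ have costs in $[w_e,N^4w_e)$, so they lie in at most $J$ classes. The classes with $x^j(e)<\eta$ contribute at most $J\eta=\delta$ in total. If $e\notin F'$, it follows that $y(e)\ge(1-\delta)(1-2\delta)\ge1-3\delta$.

Finally, $\sum_j(1+\delta)^{j+1}|x^j|\le(1+\delta)\,c\cdot x$. The two bounds of Lemma 4.1 therefore give
$$c\cdot y\le\bigl(\delta+(1+\delta)^2\bigr)\,c\cdot x,\qquad\operatorname{lp}(F')\le\frac{\Lambda_\eta}{K}(1+\delta)\,c\cdot x.$$
Substituting $c\cdot x\le(1+\delta)\operatorname{lp}(F)$ proves Items 2 and 3. ∎

## 5 Set Cover and Dominating Set

We use Lemma 4.2 to reduce the frequency until it is polylogarithmic, and then apply local rounding. This proves the following theorem.

**Theorem 5.1** (Formal version of Theorem 1.1 for Set Cover). Let $\varepsilon\in(0,1)$, and let $s\le n$ be a known upper bound on the set sizes. There is a deterministic LOCAL algorithm that outputs a set cover of cost at most $(1+\varepsilon)(1+\ln s)\operatorname{lp}(E)$ in
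$$\varepsilon^{-1}\log n\cdot\bigl(\log\log n+\log(2/\varepsilon)\bigr)^{O(1)}$$
rounds.

### 5.1 Frequency Reduction

A *subsystem* is obtained by deleting element–set incidences while keeping each element in some set. Every cover of a subsystem is a cover of the original system.

**Proposition 5.2** (Frequency reduction). Suppose the frequency is at most a known integer $f$ with $\Lambda^4\le f\le N$. In $\delta^{-1}\widetilde O(\log N)$ deterministic rounds, one can compute a subsystem with frequency at most $\lceil\sqrt f\rceil$ and fractional optimum at most $e^{10\delta}\operatorname{lp}(E)$.

*Proof.* Put $K=\lceil\sqrt f\rceil$. Then $\Lambda\le K\le N$ and $\Lambda/K\le f^{-1/4}\le\delta/2$.

Starting with $F_0=E$, apply Lemma 4.2 to $F_{i-1}$ to obtain $y_i$ and $F_i$, for $i=1,\ldots,8$. Then $\operatorname{lp}(F_i)\le f^{-i/4}\operatorname{lp}(E)$, and
$$\sum_{i=1}^8c\cdot y_i\le\frac{(1+\delta)^4}{1-\delta/2}\operatorname{lp}(E)\le(1+\delta)^5\operatorname{lp}(E).$$

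Next, compute a fractional cover $x$ of $F_8$ of cost at most $2f^{-2}\operatorname{lp}(E)$. Let $y_9$ indicate the sets with $x_S\ge1/f$. These sets cover $F_8$ because the frequency is at most $f$. Their cost is at most $2\operatorname{lp}(E)/f\le\delta\operatorname{lp}(E)$.

The entries of $y=y_1+\cdots+y_9$ are multiples of $1/K$. Moreover, $y(e)\ge1-3\delta$ for every $e$, and $c\cdot y\le(1+\delta)^6\operatorname{lp}(E)$.

Each element keeps its incidences with $K$ of the sets having $y_S>0$, or with all of them if there are fewer than $K$. In the first case, the retained sets have total $y$-value at least one. In the second, the value $y(e)$ is unchanged. Hence $y/(1-3\delta)$ is a fractional cover of the subsystem. The bound follows from $(1+\delta)^6/(1-3\delta)\le e^{10\delta}$. ∎

### 5.2 Rounding at Small Frequency

As in [5], we select sets in several steps and analyze each step by a quadratic estimator. Small steps preserve the leading coefficient of the approximation ratio.

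**Lemma 5.3** (Final rounding). Suppose the frequency is at most $f$ and the set sizes are at most $s\le N$. Put $k=\lceil\log(f/\delta)\rceil$. In $O(\delta^{-1}(k^3+k\log^*N)\log N)$ deterministic rounds, one can compute a set cover of cost at most $e^{4\delta}(1+\ln s)\operatorname{lp}(E)$.

*Proof.* Compute a fractional cover by Lemma 2.3 with $\beta=\delta$. Multiply it by $1+\delta$, round down to multiples of $2^{-k}$, and truncate at one. Rounding down removes at most $f2^{-k}\le\delta$ at each element. The result is therefore a fractional cover $x$ of cost $C\le(1+\delta)^2\operatorname{lp}(E)$.

Each element $e$ fixes a family $\mathcal S_e$ of sets containing it with $a_e:=x(\mathcal S_e)\in[1,2]$. Let $w_e$ be the minimum cost of a set containing $e$, and write $w(U)=\sum_{e\in U}w_e$. Then
$$w(E)\le\sum_e\sum_{S\ni e}c_Sx_S\le sC.$$

Put $\theta=1-\delta+\delta^2$ and $T=\lceil\ln s/(\delta-\delta^2)\rceil$, so that $\theta^T\le1/s$. Let $U_t$ be the set of elements uncovered after step $t$, with $U_0=E$. In step $t\in[T]$, apply Lemma 2.4 to the vector $p=\delta x$, whose entries are multiples of $2^{-2k}$, and to
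$$P_t(X)=c\cdot X+\theta^{T-t}\sum_{e\in U_{t-1}}w_e\Bigl(1-\sum_{S\in\mathcal S_e}X_S+\sum_{\{S,S'\}\in\binom{\mathcal S_e}{2}}X_SX_{S'}\Bigr).$$
The underlying graph joins intersecting sets. Select the sets with $X_S=1$.

If $j$ members of $\mathcal S_e$ are selected, the expression in parentheses equals $(j-1)(j-2)/2$. It is nonnegative, and it equals one when $j=0$. Thus $P_t(X)\ge c\cdot X+\theta^{T-t}w(U_t)$. On the other hand, Lemma 2.4 gives
$$P_t(X)\le\delta C+\theta^{T-t}\sum_{e\in U_{t-1}}w_e\bigl(1-\delta a_e+\delta^2a_e^2\bigr)\le\delta C+\theta^{T-t+1}w(U_{t-1}),$$
since $1-\delta a+\delta^2a^2$ is decreasing on $[1,2]$.

Finally, every element of $U_T$ selects a cheapest set containing it. Summing the preceding inequalities over $t$ bounds the total cost by
$$\theta^Tw(E)+T\delta C\le\Bigl(1+\delta+\frac{\ln s}{1-\delta}\Bigr)C\le(1+2\delta)(1+\ln s)\,C.$$
This is at most $e^{4\delta}(1+\ln s)\operatorname{lp}(E)$. The round bound follows from $T=O(\delta^{-1}\log N)$. ∎

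### 5.3 Proof of the Covering Results

*Proof of Theorem 5.1.* Increase $N$ if necessary so that $N\ge2^{16}/\varepsilon^2$. Put $D=\lceil\log\log N\rceil$, and let $\delta$ be the largest power of two not exceeding $\varepsilon/(100D)$. Then $\delta\in[1/N,1/100]$.

Start with $f=N$ and apply Proposition 5.2 as long as $f\ge\Lambda^4$. After $i$ applications, the frequency bound is $\lceil N^{2^{-i}}\rceil$, so there are at most $D$ applications. Then apply Lemma 5.3 to the final subsystem, whose sets still have size at most $s$. The resulting cover has cost at most
$$e^{(10D+4)\delta}(1+\ln s)\operatorname{lp}(E)\le(1+\varepsilon)(1+\ln s)\operatorname{lp}(E).$$

The frequency reductions take $D\delta^{-1}\widetilde O(\log N)$ rounds. In the final rounding we have $f<\Lambda^4$, so $k=O(\log\log N+\log(2/\varepsilon))$. Since $\delta^{-1}=O(D/\varepsilon)$ and $\log N=O(\log n+\log(2/\varepsilon))$, the stated round bound follows. ∎

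**Corollary 5.4** (Dominating Set). On graphs with a known maximum-degree bound $\Delta<n$, weighted Dominating Set has a deterministic $(1+\varepsilon)(1+\ln(\Delta+1))$-approximation within the round bound of Theorem 5.1.

*Proof.* Each vertex simulates one element and one set, namely its closed neighborhood. Apply Theorem 5.1 with $s=\Delta+1$. ∎

## 6 Independent Sets and Hypergraph Matching

For packing, the parts on which sampling fails can simply be abandoned. A single application of Proposition 3.1 therefore suffices.

**Theorem 6.1** (Sparse fractional packings). In $\widetilde O(\log N)$ deterministic rounds, one can compute a fractional packing of value at least $\nu/64$ whose entries are multiples of $2^{-k}$, where $k=O(\log\log N)$.

We use the sampling experiment with $K=\lceil20\ln^2N\rceil$ and a fractional packing $x$. Let $\mathcal D_A$ be the family of sets drawn by the groups in $A$. Define $B_A$ to be the event that
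$$x(A)\ge|A|/4\qquad\text{and}\qquad\nu(\mathcal D_A)\le x(A)/4.$$
This is a local rule.

**Lemma 6.2** (Packing number of the sample). For every nonempty $A$, we have $\Pr[B_A]\le N^{-7|A|}$.

*Proof.* Assume $x(A)\ge|A|/4$, and put $t=x(A)/4$. At least one set is drawn, so $B_A$ is impossible unless $t\ge1$. Let
$$\ell=\lceil16t\ln N\rceil\le5x(A)\ln N.$$
Given a sequence of $\ell$ elements, call a set *heavy* if it contains at least $\ell/(2t)$ terms of the sequence.

If $B_A$ occurs, LP duality gives a distribution on elements under which each set of $\mathcal D_A$ has probability at least $1/t$. Draw the sequence independently from this distribution. By (1), each set of $\mathcal D_A$ fails to be heavy with probability at most $e^{-\ell/(8t)}\le N^{-2}$. Hence some sequence makes every drawn set heavy.

Now fix a sequence. Since $x$ is a fractional packing, the heavy sets have total $x$-value at most $2t=x(A)/2$. Let $u_g$ be the $x$-value of the non-heavy sets in group $g$. All draws in $A$ are heavy with probability
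$$\prod_{g\in A:\,x(g)>0}\Bigl(1-\frac{u_g}{x(g)}\Bigr)^{\lceil Kx(g)\rceil}\le\exp\Bigl(-K\sum_{g\in A}u_g\Bigr)\le e^{-Kx(A)/2}.$$
A union bound over the sequences gives
$$\Pr[B_A]\le N^\ell e^{-Kx(A)/2}\le e^{-5x(A)\ln^2N}\le N^{-7|A|},$$
where the last step uses $\ln N\ge28/5$. ∎

*Proof of Theorem 6.1.* We may assume $\mathcal S\ne\varnothing$, so $\nu\ge1$. Apply Lemma 2.3 with $\beta=1/4$ and round down to multiples of $N^{-2}$. This gives a fractional packing $x$ with $|x|\ge\nu/2$.

Apply Proposition 2.1 to the graph joining intersecting sets. Use the selected sets as leaders, and assign each set to its nearest leader. The leaders are pairwise disjoint, so $|V(H)|\le\nu$. By Lemma 6.2, we can compute the draws using Proposition 3.1. The family $\mathcal D$ of drawn sets has size at most $(K+1)\nu$ by (3).

The groups with $x(g)\ge1/4$ have total $x$-value at least $\nu/4$. Apply Item 2 of Lemma 3.3 to them with weights $x(g)$. It gives disjoint, nonadjacent compact collections $A_i$ with $\sum_ix(A_i)\ge\nu/8$ and $x(A_i)\ge|A_i|/4$. Sets from different collections are disjoint, and no $B_{A_i}$ occurs. Thus
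$$\nu(\mathcal D)\ge\sum_i\nu(\mathcal D_{A_i})\ge\sum_i\frac{x(A_i)}4\ge\frac{\nu}{32}.$$

Apply Lemma 2.3 to $\mathcal D$ to obtain a fractional packing of value at least $3\nu/128$. Round it down to multiples of $2^{-k}$, where $k=\lceil\log(128(K+1))\rceil$. This loses at most $2^{-k}|\mathcal D|\le\nu/128$. ∎

**Corollary 6.3** (Formal version of Theorem 1.2). In $\widetilde O(\log n)$ deterministic LOCAL rounds, one can compute:

1. an independent set of size at least $n/(256(\Delta+1))$ in an $n$-vertex graph of maximum degree $\Delta$;
2. a $256r$-approximate maximum matching in a hypergraph of rank $r$, when the network is its $n$-vertex incidence graph.

*Proof.* Given a graph, apply Theorem 6.1 to its system of closed neighborhoods, obtaining a vector $x$ indexed by the vertices. Apply Lemma 2.4 with
$$p=x/2,\qquad L(X)=-\sum_vX_v,\qquad Q(X)=\sum_{uv}X_uX_v.$$
Every neighborhood has $p$-value at most $1/2$, so $2Q(p)\le|p|/2$. The number of selected vertices therefore exceeds the number of edges between them by at least $|p|/2\ge\nu/256$. Deleting the endpoint with the larger identifier from each such edge leaves an independent set of size at least $\nu/256$.

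For Item 1, the constant vector $1/(\Delta+1)$ shows that $\nu\ge n/(\Delta+1)$.

For Item 2, use the graph joining intersecting hyperedges. Each hyperedge meets at most $r$ members of a maximum matching $M$. Hence $\mathbf 1_M/r$ is a fractional packing of closed neighborhoods, and $\nu\ge|M|/r$. ∎
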